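\documentclass[11pt,oneside,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\usepackage{paralist}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\M}{\mathscr{M}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Id}{Id}

\title{\bfseries Periods, curvature and collapse in $G_2$-moduli spaces}
\author{Claude}
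\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that the diameter of a compact $G_2$-manifold $(M,\varphi)$ of unit volume is bounded below by a universal power of the period $-\langle p_1(M)\cup[\varphi],[M]\rangle$. We deduce the swampland distance conjecture, with an exponentially light Kaluza--Klein tower, along every affine line in a $G_2$-moduli space whose limit class pairs non-trivially with $p_1(M)$ and on which the volume vanishes to positive order. No assumption is made on how $M$ was constructed. The main step is an $L^2$-curvature estimate for compact manifolds with a parallel spinor, in any dimension, which requires no non-collapsing hypothesis: we show that the Jiang--Naber bound holds with a constant polynomial in the volume ratio. We also show that the moduli space of unit-volume metrics with holonomy $G_2$ has no compact component of positive dimension.
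\end{abstract}

\tableofcontents

\section{Introduction and motivation}

The metric of a compact $G_2$-manifold $M$ is encoded by a parallel $3$-form $\varphi$, and its small deformations are parametrised by the periods of $\varphi$, that is, by the class $[\varphi]\in H^3(M)$. A basic problem, in geometry and in M-theory, is to predict from the periods what happens to the metric along a large deformation. Physics suggests an answer. The swampland distance conjecture of Ooguri and Vafa \cite{OV} asserts that an infinite tower of states becomes exponentially light as one travels to infinite distance in a moduli space. The geometric candidate for this tower is the spectrum of the Laplacian, whose eigenvalues are the squared Kaluza--Klein masses. At fixed volume, one is thus led to expect that the manifold collapses at an exponential rate.

For Calabi--Yau manifolds such questions can be attacked with algebraic geometry. Schmid's theory \cite{Schmid} describes the asymptotics of the periods, and it underlies the relation between finite Weil--Petersson distance and non-collapsing \cite{Wang,Tosatti}. It is also the basis of the evidence for the distance conjecture given in \cite{GPV,CGV}, and the Kaluza--Klein tower has been computed numerically for the quintic \cite{AR}.

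These tools are missing in $G_2$-geometry, where Joyce's description of the moduli space \cite{Joyce} is local. Langlais \cite{LPeriods} introduced a period map which determines the natural metric of the moduli space, in close analogy with the Calabi--Yau case. He also gave cohomological conditions for a limit to lie at finite distance \cite{LIncomplete}, and described the low eigenvalues of twisted connected sums with a long neck \cite{LNeck}. However, our knowledge of collapsing $G_2$-metrics comes from constructions in which the collapse is built in. We know of no earlier result which forces a general $G_2$-manifold to collapse at a definite rate.

In the present paper we prove such a result. Let $P$ be the linear form on $H^3(M)$ given by $P(\xi)=-\langle p_1(M)\cup\xi,[M]\rangle$. We show that there are universal constants $\alpha,C>0$ such that every compact $G_2$-manifold of unit volume satisfies
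\begin{equation}\label{eq:introP}
P([\varphi])^{\alpha}\le C\diam(M,g_\varphi)
\end{equation}
(Theorem \ref{thm:period}). Now consider a path of torsion-free $G_2$-structures with $[\varphi_s]=\xi+s\zeta$ for $s\in(0,1]$. Assume that $P(\xi)\neq0$ and that the volume is $O(s^\beta)$ for some $\beta>0$. After rescaling to unit volume, the eigenvalues of the Laplacian satisfy
\begin{equation}\label{eq:introDC}
\sqrt{\lambda_j(s)}\le A\,j\,\exp\Big(-\frac{\alpha\sqrt{3\beta}}{7}\,L(s)\Big),\qquad j\ge1,
\end{equation}
where $L(s)$ is the length travelled in the moduli space and $A$ depends only on the path (Theorem \ref{thm:distance}). This is the distance conjecture along the path. When the holonomy is $G_2$, every projective line in the moduli space has at least one end with $P(\xi)\neq0$, and the metric degenerates there (Theorem \ref{thm:lines}).

By Chern--Weil theory, $P([\varphi])$ is a multiple of $\int|\Rm|^2$. Jiang and Naber \cite{JN}, building on \cite{CN}, bounded this integral on non-collapsed balls with bounded Ricci curvature. Their theorem already implies that the diameter in \eqref{eq:introP} tends to infinity with $P([\varphi])$. But their constant depends on the lower volume bound through compactness arguments, and gives no rate; recent extensions such as \cite{HZ} also assume non-collapsing. An exponential rate in \eqref{eq:introDC} calls for a polynomial dependence. Most of this article is devoted to proving that, on a compact $n$-manifold with a parallel spinor,
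\begin{equation}\label{eq:introL2}
r^{4-n}\int_{B_r(x)}|\Rm|^2\le C\left(\frac{r^n}{\Vol B_r(x)}\right)^{N}
\end{equation}
with $C$ and $N$ depending only on $n$ (Theorem \ref{thm:L2}). This also applies to Calabi--Yau, hyperk\"ahler and $Spin(7)$-manifolds.

The proof of \eqref{eq:introL2} does not use the main results of \cite{CN,JN}, but it borrows several ideas. Summing the pinching of a monotone quantity over quantitatively independent points goes back to Naber and Valtorta \cite{NV}. The control of curvature by this pinching and the use of bi-Lipschitz harmonic maps come from \cite{JN}, and Lemmas \ref{lem:euler} and \ref{lem:nondeg} are counterparts of the sharp splitting and nondegeneration theorems of Cheeger, Jiang and Naber \cite{CJN}. That special holonomy turns a few almost parallel sections into a frame was observed by Ammann and Sprouse \cite{AS}. The new point is to make every step uniform in the collapsing. For this we replace neck decompositions by a single ball, which maximises the energy weighted by a large power of the volume ratio, and we use the curvature itself as the reference measure on that ball.

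\subsection*{Organisation of the paper}

Section \ref{sec:background} recalls what we need about $G_2$-moduli spaces and about analysis on Ricci-flat manifolds. In Section \ref{sec:pinching} we derive estimates which are linear in the pinching of the Bishop--Gromov ratio, together with a spectral gap for vector fields. The estimate \eqref{eq:introL2} is proved in Section \ref{sec:L2}. Section \ref{sec:moduli} contains the applications to moduli spaces, and ends with a discussion of the cases of the distance conjecture that remain open.

\section{Background}\label{sec:background}

All manifolds are connected, and cohomology has real coefficients.

\subsection{$G_2$-manifolds and their moduli spaces}

We follow the conventions of \cite{Joyce,LPeriods}. A torsion-free $G_2$-structure $\varphi$ on a compact $7$-manifold $M$ determines a Ricci-flat metric $g_\varphi$ with a nonzero parallel spinor. The volume is homogeneous of degree $7/3$ in $\varphi$, so that
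\[
\hat\varphi=\Vol(\varphi)^{-3/7}\varphi
\]
has unit volume. By \cite[\S10.2]{Joyce}, there is a universal constant $c_0>0$ such that
\begin{equation}\label{eq:CW}
P([\varphi])=-\langle p_1(M)\cup[\varphi],[M]\rangle=c_0\int_M|\Rm|^2 .
\end{equation}
In particular $P([\varphi])>0$ as soon as $p_1(M)\neq0$, which is the case when the holonomy is exactly $G_2$.

Assume that $b^1(M)=0$. Let $\M$ be the space of torsion-free $G_2$-structures modulo the diffeomorphisms acting trivially on $H^3(M)$, and let $\M_1\subset\M$ be the locus of unit volume. The map $\varphi\mapsto[\varphi]$ is a local diffeomorphism $\M\to H^3(M)$ \cite[\S10.4]{Joyce}. In these affine coordinates, the volume-normalised $L^2$-metric $\G$ is the Hessian of $\F=-3\log\Vol$. It splits as $\G=\frac17d\F^2+\G_1$, where $\G_1$ is the $L^2$-metric of $\M_1$ (see \cite[\S2.3]{LPeriods}).

We call a continuous path $\{\varphi_s\}$ in $\M$ \emph{affine} if $[\varphi_s]$ is an affine function of $s$. If we put $\nu(s)=\Vol(\varphi_s)^{3/7}$ along such a path, then $\F=-7\log\nu$ and
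\begin{equation}\label{eq:speed}
\Big|\frac{d\hat\varphi_s}{ds}\Big|^2_{\G_1}=\F''-\frac{(\F')^2}{7}=-7\,\frac{\nu''}{\nu}.
\end{equation}
In particular $\nu$ is concave.

\subsection{Analysis on Ricci-flat manifolds}\label{sub:facts}

Let $(M^n,g)$ be a compact Ricci-flat manifold. The letters $c,C$ denote positive constants depending only on $n$, and $\fint$ denotes an average with respect to the Riemannian volume. We measure collapsing by
\[
S(x,r)=\log\frac{\omega_nr^n}{\Vol B_r(x)},
\]
where $\omega_n$ is the volume of the Euclidean unit ball. The Bishop--Gromov inequality gives, for $r\le R$,
\begin{equation}\label{eq:BG}
0\le S(x,r)\le S(x,R)\le S(x,r)+n\log\frac Rr,\qquad |S(x,r)-S(y,r)|\le\frac{n\,d(x,y)}{r}.
\end{equation}
We use without comment the resulting comparison between the volumes of nearby balls, and the Vitali covering lemma.

We also need the following standard facts about a ball $B=B_r(x)$ with $r\le\diam(M)/10$. None of them requires a lower bound on the volume, apart from the explicit hypothesis in (F6).

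\begin{enumerate}[(F1)]
\item The Poincar\'e inequality $\fint_B|f-\fint_Bf|\le Cr\fint_B|\nabla f|$ holds \cite{Buser}.

\item If $z\in H^1_0(B)$ then $\fint_Bz^2\le Cr^2\fint_B|\nabla z|^2$. If moreover $\Delta z=\Div Y+f$ weakly, then $|z|\le C(r\sup|Y|+r^2\sup|f|)$. This follows from the Sobolev inequality of \cite{SC} and Moser iteration.

\item If $\Delta f$ is constant on $B$, then $\Delta|\nabla f|^2=2|\nabla^2f|^2$, and for $\tau<1$ we have $|\nabla f|^2\le C(\tau)\fint_B|\nabla f|^2$ on $B_{\tau r}(x)$ \cite{LS}. If $f$ is harmonic, also $|\nabla f|\le C(\tau)r^{-1}\sup_B|f|$ on $B_{\tau r}(x)$ \cite{CY}.

\item There is a cutoff function $\chi\ge0$, compactly supported in $B$ and equal to $1$ on $B_{r/2}(x)$, with $|\Delta\chi|\le Cr^{-2}$. Moreover, for $A_1,A_2\subset B_{r/2}(x)$ and $f\ge0$, the integrals of $f$ along minimising geodesics $\gamma_{y_1y_2}$ satisfy the segment inequality \cite{CC}:
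\[
\int_{A_1\times A_2}\int_{\gamma_{y_1y_2}}f\le Cr\,(\Vol A_1+\Vol A_2)\int_Bf .
\]

\item For each $\epsilon>0$ there are $\theta,\delta>0$, depending on $n$ and $\epsilon$, with the following property. If $u:B\to\R^n$ is harmonic and $\fint_B|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}|\le\delta$ for all $i,j$, then $S(x,\theta r)\le\epsilon$. This is the almost splitting theorem \cite{CC} for $n$ functions (see also \cite[\S1.1]{CN}), combined with volume convergence \cite{Colding}.

\item There is $\epsilon_0=\epsilon_0(n)>0$ such that, if $S(x,r)\le2\epsilon_0$, then on $B_{cr}(x)$ we have $|\Rm|\le Cr^{-2}$, and there are harmonic coordinates in which the metric has uniform scale-invariant bounds of all orders \cite{Anderson}.
\end{enumerate}

\section{Volume pinching and almost parallel vector fields}\label{sec:pinching}

In this section $M$ is compact and Ricci-flat of dimension $n\ge5$, and all radii are at most $\diam(M)/20$. In \S\ref{sub:laplace} we draw two consequences of the Laplacian comparison theorem. The parallel spinor comes in only in \S\ref{sub:gap}.

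\subsection{Consequences of the Laplacian comparison}\label{sub:laplace}

Fix $x\in M$, write $B_\rho=B_\rho(x)$, and let $q=\frac12d(x,\cdot)^2$. In the sense of distributions $\Delta q=n-\sigma$, where $\sigma$ is a nonnegative measure.

\begin{lem}\label{lem:average}
For almost every $\rho$ we have $\rho\,\partial_\rho S(x,\rho)=\sigma(B_\rho)/\Vol B_\rho$. If $r\le R$ and $f$ is smooth near $\overline{B_R}$, then
\[
\left|\fint_{B_R}f-\fint_{B_r}f-\int_r^R\fint_{B_\rho}\Big(\frac{\rho^2}2-q\Big)\Delta f\;\frac{d\rho}\rho\right|\le2\sup_{B_R}|f|\,\big(S(x,R)-S(x,r)\big).
\]
\end{lem}

\begin{proof}
Test $\Delta q$ against $f$ times a Lipschitz approximation of the indicator function of $B_\rho$. For almost every $\rho$, this gives
\[
\rho\,\frac{d}{d\rho}\int_{B_\rho}f=n\int_{B_\rho}f-\int_{B_\rho}f\,d\sigma+\int_{B_\rho}\langle\nabla f,\nabla q\rangle .
\]
The last term equals $\int_{B_\rho}(\rho^2/2-q)\Delta f$. The case $f=1$ is the first claim. Combining it with the general case, we obtain
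\[
\rho\,\frac d{d\rho}\fint_{B_\rho}f=\fint_{B_\rho}\Big(\frac{\rho^2}2-q\Big)\Delta f-\frac1{\Vol B_\rho}\int_{B_\rho}\Big(f-\fint_{B_\rho}f\Big)d\sigma,
\]
and it remains to integrate in $\rho$.
\end{proof}

On a cone, $\frac12d(x,\cdot)^2$ has Hessian $g$. The next lemma provides an approximate solution of this equation. It will be essential that the error in the Hessian is linear in the pinching.

\begin{lem}\label{lem:euler}
Let $e=S(x,4r)-S(x,2r)$. There is a function $b$ on $B_r$ with $\Delta b=n$ and
\[
|\nabla b|\le Cr,\qquad\fint_{B_r}|\nabla^2b-g|^2\le Ce,\qquad|b-q|\le Ce^{\frac1{n+1}}r^2 .
\]
\end{lem}

\begin{proof}
Rescale so that $r=1$. By Lemma \ref{lem:average} we have $\sigma(B_2)\le Ce\Vol B_2$, and $e\le C$ by \eqref{eq:BG}. Solve $\Delta b=n$ on $B_2$ with $h=q-b\in H^1_0(B_2)$. Since $\Delta h=\Div\nabla q-n$, (F2) gives $|h|\le C$. Since also $-\Delta h=\sigma$, every bounded $z\in H_0^1(B_2)$ satisfies
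\[
\Big|\int_{B_2}\langle\nabla h,\nabla z\rangle\Big|\le\sigma(B_2)\sup|z| .
\]
We apply this to three functions: $h$ itself, the solution of $-\Delta z=\operatorname{sign}h$, and the solution of $\Delta z=\Div(\nabla h/|\nabla h|)$. The last two are bounded by (F2). Hence
\begin{equation}\label{eq:hL1}
\fint_{B_2}\big(|\nabla h|^2+|h|+|\nabla h|\big)\le Ce .
\end{equation}
By (F3), $|\nabla b|\le C$ on $B_{3/2}$. Thus $|\nabla h|\le C$ there, and the $L^1$-bound on $h$ gives $|h|^{n+1}\le Ce$ on $B_1$.

Finally, as $|\nabla q|^2=2q$, the function
\[
Q=|\nabla b|^2-2b=-2\langle\nabla q,\nabla h\rangle+|\nabla h|^2+2h
\]
satisfies $\fint_{B_2}|Q|\le Ce$ by \eqref{eq:hL1}. On the other hand $\Delta Q=2|\nabla^2b|^2-2n=2|\nabla^2b-g|^2$. Integrating against the cutoff of (F4) gives the Hessian estimate.
\end{proof}

\subsection{A spectral gap}\label{sub:gap}

From now on we assume that $M$ has a parallel spinor $\psi$ of unit length, and we set
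\[
k=n-4 .
\]
The next lemma says that a ball which is almost conical, but not almost Euclidean, carries at most $k$ almost parallel vector fields.

\begin{lem}\label{lem:gap}
There are $\delta_0,\theta_0\in(0,1)$ depending only on $n$, with $\theta_0$ a power of $2$, for which the following holds. Suppose that
\begin{equation}\label{eq:gaphyp}
S(y,\theta_0r)>\epsilon_0\quad\text{and}\quad S(y,4r)-S(y,2r)\le\delta_0,
\end{equation}
and let $B$ be a ball of radius at most $4r$ containing $B_r(y)$. Then there is no $(k+1)$-dimensional space of smooth square-integrable vector fields on $B$ all of whose elements satisfy $r^2\int_B|\nabla V|^2\le\delta_0\int_B|V|^2$.
\end{lem}

\begin{proof}
We begin with some linear algebra. The stabiliser in $Spin(n)$ of $k+1=n-3$ linearly independent vectors is $Spin(3)=SU(2)$. Under this subgroup the spinor representation is a sum of copies of $\mathbb{C}^2$. Therefore $Spin(n)$ acts freely on the set of tuples $(\psi,v_0,\dots,v_k)$, where $\psi$ is a unit spinor and the $v_a$ are linearly independent.

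Take local orthonormal frames of the vector bundle associated with $\R^n$ over the quotient, and multiply them by cutoff functions whose squares sum to $1$. This produces finitely many smooth, compactly supported, equivariant maps $\Phi_j(\psi,v_0,\dots,v_k)\in\R^n$ such that $\sum_j\Phi_j\otimes\Phi_j=\Id$ whenever $(v_0,\dots,v_k)$ is close to being orthonormal. These maps depend only on $n$.

Now take $r=1$, and suppose that a space as in the statement exists. Choose a basis $V_0,\dots,V_k$ with $\fint_B\langle V_a,V_b\rangle=\delta_{ab}$. By (F1), $\fint_B|\langle V_a,V_b\rangle-\delta_{ab}|\le C\sqrt{\delta_0}$. The vector fields $Y_j=\Phi_j(\psi,V_0,\dots,V_k)$ are bounded, and $|\nabla Y_j|\le C\sum_a|\nabla V_a|$ because $\psi$ is parallel. Outside a set of relative volume $C\sqrt{\delta_0}$, their Gram matrix is an orthogonal projector of rank $n$. By (F1) again, it is $C\sqrt{\delta_0}$-close on average to a constant such projector $\Pi$. An orthonormal basis of the image of $\Pi$ therefore gives bounded linear combinations $X_1,\dots,X_n$ of the $Y_j$ such that
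\[
\fint_{B_1(y)}|\langle X_i,X_j\rangle-\delta_{ij}|\le C\sqrt{\delta_0},\qquad\fint_{B_1(y)}|\nabla X_i|^2\le C\delta_0 .
\]

Let $b$ be given by Lemma \ref{lem:euler} on $B_1(y)$, and put $f_i=\langle\nabla b,X_i\rangle$. Then $\fint_{B_1(y)}|\nabla f_i-X_i|^2\le C\delta_0$. Let $u_i$ be the harmonic function with $z_i=f_i-u_i\in H^1_0(B_1(y))$. We have
\[
\int|\nabla z_i|^2=\int\langle\nabla f_i-X_i,\nabla z_i\rangle-\int z_i\Div X_i ,
\]
so that $\fint|\nabla z_i|^2\le C\delta_0$ by (F2). Hence $\fint_{B_1(y)}|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}|\le C\sqrt{\delta_0}$. For $\delta_0$ and $\theta_0$ small enough, (F5) gives $S(y,\theta_0)\le\epsilon_0$, which contradicts \eqref{eq:gaphyp}.
\end{proof}

\begin{cor}\label{cor:poincare}
In the setting of Lemma \ref{lem:gap}, let $\mathcal W$ be a $k$-dimensional space of vector fields on $B$ on which $r^2\int_B|\nabla W|^2\le\frac{\delta_0}2\int_B|W|^2$. Then any vector field $Z$ which is $L^2$-orthogonal to $\mathcal W$ satisfies $\int_B|Z|^2\le Cr^2\int_B|\nabla Z|^2$.
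\end{cor}

\begin{proof}
If $Z\neq0$ and $r^2\int_B|\nabla Z|^2\le\frac{\delta_0}2\int_B|Z|^2$, then $\mathcal W\oplus\R Z$ contradicts the lemma.
\end{proof}

\section{The $L^2$-curvature estimate}\label{sec:L2}

This section is devoted to the proof of our main analytic result:

\begin{thm}\label{thm:L2}
For each $n\ge5$ there are constants $C$ and $N$ with the following property. Let $(M^n,g)$ be a compact Riemannian spin manifold with a nonzero parallel spinor. Then for all $x\in M$ and $r>0$,
\[
r^{4-n}\int_{B_r(x)}|\Rm|^2\le C\left(\frac{r^n}{\Vol B_r(x)}\right)^N .
\]
\end{thm}

We argue on a ball where the weighted energy is nearly maximal, which is chosen in \S\ref{sub:extremal}. When $N$ is large, the curvature in this ball concentrates near points where $S$ is almost constant across scales. In \S\ref{sub:trace} and \S\ref{sub:heavy} we show that most of the curvature lies close to an approximate $k$-plane at every scale where its density remains large. In \S\ref{sub:map} we build a map to $\R^k$ which is bi-Lipschitz on these scales. A packing argument then shows that the density cannot drop, although it has to since $M$ is smooth.

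\subsection{An extremal ball}\label{sub:extremal}

Let $K=2^{10}$ and define
\[
w(x,r)=\max\{S(y,Kr):d(x,y)\le Kr\}.
\]
By \eqref{eq:BG}, $S(x,r)\le w(x,r)\le S(x,r)+C$. For a number $N$ to be chosen, let
\[
\Theta=\sup\Big\{r^{-k}e^{-Nw(x,r)}\int_{B_r(x)}|\Rm|^2\ :\ x\in M,\ 0<r\le\diam(M)/K\Big\}.
\]
This is finite since $M$ is smooth and compact. It suffices to prove that $\Theta\le C$ for some $N=N(n)$. Indeed, this gives the theorem for $r\le\diam(M)/K$. The case $r\le\diam(M)$ follows by covering, and larger radii follow because $B_r(x)=M$ for $r>\diam(M)$.

Choose a ball on which the above quantity is at least $\Theta/2$. Rescale the metric so that it is a unit ball $B_1(x_0)$, and put $w_0=w(x_0,1)$. If $w_0\le2\epsilon_0$, then $|\Rm|\le C$ on $B_1(x_0)$ by (F6), and so $\Theta\le C$. Hence it is enough to derive a contradiction from the assumptions
\begin{equation}\label{eq:assume}
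\Theta\ge1\quad\text{and}\quad w_0>2\epsilon_0 .
\end{equation}

Define a measure by $\mu(A)=\Theta^{-1}e^{-Nw_0}\int_A|\Rm|^2$. By construction,
\begin{equation}\label{eq:top}
\mu(B_1(x_0))\ge\tfrac12,\qquad\text{and}\qquad S(y,\rho)\le w_0\quad\text{for }y\in B_K(x_0),\ \rho\le K .
\end{equation}
Moreover, for $y\in B_{K/2}(x_0)$ and $\rho\le\frac12$ we have
\begin{equation}\label{eq:upper}
w(y,\rho)\le w_0\quad\text{and}\quad\mu(B_\rho(y))\le\rho^ke^{-N(w_0-w(y,\rho))}.
\end{equation}
In particular, by covering,
\begin{equation}\label{eq:ahlfors}
\mu(B_\rho(y))\le C\rho^k\qquad\text{for }y\in B_{100}(x_0),\ \rho\le100 .
\end{equation}

Three small parameters $\gamma$, $\eta$ and $\kappa$ will be fixed, in this order, each in terms of $n$ and the previous ones. The number $N\ge(n+2)/\delta_0$ is fixed last. As before, $c$ and $C$ depend only on $n$, whereas $c_\eta$ and $C_\eta$ may also depend on $\gamma$ and $\eta$. We write $o(1)$ for a quantity bounded by a function of $n,\gamma,\eta,\kappa$ which tends to zero with $\kappa$. None of these depends on $N$.

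By a \emph{scale} we mean one of the numbers $s=2,1,\frac12,\frac14,\dots$ We assume that $\eta\le2^{-k-1}$ and $\kappa\le\min(\epsilon_0,\delta_0,\theta_0,\eta/4)$.

\subsection{Curvature and independent dilations}\label{sub:trace}

If $\nabla^2b=g$, then $\Rm(\cdot,\cdot)\nabla b=0$. A Ricci-flat curvature tensor which annihilates $k+1=n-3$ independent vectors is a Ricci-flat curvature tensor in dimension $3$, and so it vanishes. Quantitatively, if $|\sum a_iv_i|\ge\tau|a|$ for all $a\in\R^{k+1}$, then
\begin{equation}\label{eq:algebra}
|\Rm|\le C\tau^{-1}\sum_{i=0}^k|\Rm(\cdot,\cdot)v_i| .
\end{equation}
This holds for orthonormal vectors by finite-dimensionality, and in general by linearity. The following proposition is an integral version of this remark, valid without any lower bound on the volume.

\begin{prop}\label{prop:trace}
Let $x\in B_1(x_0)$ and let $s$ be a scale. Let $b_0,\dots,b_k$ be functions on $B_{4s}(x)$ with $\Delta b_i=n$ and $|\nabla b_i|\le Cs$, and put $E=\sum_i|\nabla^2b_i-g|^2$. Let $\tau\in(0,1)$ and $0<\theta\le c_1\tau^2$, where $c_1=c_1(n)$ is small. Denote by $U$ the set of points $z\in B_s(x)$ such that
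\[
\fint_{B_{\theta s}(z)}\Big|\sum_ia_i\nabla b_i\Big|^2\ge\tau^2s^2|a|^2\qquad\text{for all }a\in\R^{k+1}.
\]
Then $\mu(U)\le C(\tau,\theta)\,s^k\fint_{B_{4s}(x)}E$.
\end{prop}

\begin{proof}
We consider only radii of the form $\rho=2^{-j}\theta s$ with $j\ge0$. For $z\in U$, let $\rho_z$ be the largest such radius for which
\[
\text{(a)}\ \ \fint_{B_\rho(z)}E>1\qquad\text{or}\qquad\text{(b)}\ \ S(z,\rho)\le\epsilon_0 .
\]
It exists because (b) holds for small $\rho$.

For $\rho>\rho_z$ we have $\fint_{B_\rho(z)}|\nabla^2b_i|^2\le C$. By (F1), the averages of the Gram matrix $\Gamma=(\langle\nabla b_i,\nabla b_j\rangle)$ over $B_\rho(z)$ and $B_{\rho/2}(z)$ then differ by at most $Cs\rho$. These errors sum to at most $C\theta s^2$, so for $c_1$ small,
\begin{equation}\label{eq:gram}
\fint_{B_\rho(z)}\Gamma\ge\tfrac12\tau^2s^2\Id\qquad\text{for }\rho\ge\rho_z .
\end{equation}
Consequently, for $\rho>\rho_z$, every $V$ in the span of the $\nabla b_i$ satisfies
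\[
\rho^2\int_{B_\rho(z)}|\nabla V|^2\le C\theta^2\tau^{-2}\int_{B_\rho(z)}|V|^2\le\delta_0\int_{B_\rho(z)}|V|^2 .
\]
If in addition $\theta_0\rho>\rho_z$, then $S(z,\theta_0\rho)>\epsilon_0$, and Lemma \ref{lem:gap} forces $S(z,4\rho)-S(z,2\rho)>\delta_0$. Adding up these drops and using \eqref{eq:top}, we find
\begin{equation}\label{eq:drop}
0\le S(z,\rho_z)\le w_0-\delta_0\log\frac{\theta s}{\rho_z}+C .
\end{equation}

Suppose first that (a) holds at $\rho=\rho_z$. Since $w(z,5\rho)\le w_0$ and $N\ge4/\delta_0$, we may replace $N$ by $4/\delta_0$ in \eqref{eq:upper}. As $w(z,5\rho)\le S(z,\rho)+C$, \eqref{eq:drop} yields
\[
\mu(B_{5\rho}(z))\le C\rho^k\Big(\frac\rho{\theta s}\Big)^4=C\theta^{-4}s^k\Big(\frac\rho s\Big)^n\le C\theta^{-4}s^k\,\frac{\Vol B_\rho(z)}{\Vol B_{4s}(x)} .
\]
By (a), $\Vol B_\rho(z)\le\int_{B_\rho(z)}E$. The Vitali lemma then gives the desired bound for the set of all such points $z$.

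Otherwise, at $\rho=\rho_z$, condition (b) holds and $\fint_{B_\rho(z)}E\le1$. The tensors $\nabla^2b_i-g$ lie in the kernel of the Lichnerowicz Laplacian, because $M$ is Ricci-flat and $\Delta b_i$ is constant. By (F6) and interior elliptic estimates,
\[
E\le C\ \text{ on }B_{c\rho}(z),\qquad|\nabla^3b_i|^2(z)\le C\rho^{-2}\fint_{B_\rho(z)}E .
\]
The first bound allows us to continue the argument for \eqref{eq:gram} down to radius zero, so that $\Gamma(z)\ge\frac12\tau^2s^2\Id$. The Ricci identity bounds $|\Rm(\cdot,\cdot)\nabla b_i|$ by $C|\nabla^3b_i|$. Hence, by \eqref{eq:algebra},
\[
|\Rm|^2(z)\le\frac{C}{\tau^2s^2\rho^2}\fint_{B_\rho(z)}E\le\frac C{\tau^2s^4}\Big(\frac s\rho\Big)^{n+2}\fint_{B_{4s}(x)}E .
\]
By \eqref{eq:drop}, $(s/\rho)^{n+2}\le C(\theta)e^{(n+2)w_0/\delta_0}\le C(\theta)\,\Theta e^{Nw_0}$. We conclude by integrating in $z$, since $\Vol B_s(x)\le Cs^n$.
\end{proof}

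\subsection{Heavy balls}\label{sub:heavy}

For each scale $s$, consider the set of pinched points
\[
A_s=\{y\in B_4(x_0):S(y,\kappa s)\ge w_0-\kappa\}.
\]
If $y\in A_s$, then $S(y,\cdot)$ takes values in $[w_0-\kappa,w_0]$ on the interval $[\kappa s,K]$. In particular, by \eqref{eq:assume}, hypothesis \eqref{eq:gaphyp} holds at $y$ with $r=s$. Define
\[
e_s(y)=\begin{cases}S(y,64s)-S(y,32s)&\text{if }y\in A_s,\\0&\text{otherwise,}\end{cases}\qquad\qquad\epsilon_s(x)=s^{-k}\int_{B_s(x)}e_s\,d\mu .
\]
By monotonicity, $\sum_se_s(y)\le\kappa$ for every $y$. Hence \eqref{eq:ahlfors} and Fubini's theorem give
\begin{equation}\label{eq:carleson}
\epsilon_s\le C\kappa\ \text{ on }B_1(x_0),\qquad\int_{B_1(x_0)}\sum_s\epsilon_s\,d\mu\le C\int\sum_se_s\,d\mu\le C\kappa .
\end{equation}

The next lemma is the only place where $N$ has to be large in terms of $\kappa$.

\begin{lem}\label{lem:pinched}
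If $N\ge N(n,\kappa)$, then $\mu(B_s(x)\setminus A_s)\le\kappa s^k$ for all $x\in B_1(x_0)$ and all scales $s$.
\end{lem}

\begin{proof}
Let $y\in B_s(x)\setminus A_s$ and $\rho=\kappa^2s/(2nK)$. If $d(y,y')\le K\rho$, then \eqref{eq:BG} gives
\[
S(y',K\rho)\le S(y',\kappa s)\le S(y,\kappa s)+\kappa/2\le w_0-\kappa/2 .
\]
Thus $\mu(B_\rho(y))\le s^ke^{-N\kappa/2}$ by \eqref{eq:upper}. The set $B_s(x)\setminus A_s$ is covered by $C(\kappa)$ such balls.
\end{proof}

\begin{Def}
A point $x\in B_1(x_0)$ is \emph{heavy} at scale $s$ if $\mu(B_s(x))\ge\eta s^k$. We denote by $r_x$ the smallest scale such that $x$ is heavy at all scales in $[r_x,2]$.
\end{Def}

This makes sense: every $x\in B_1(x_0)$ is heavy at scale $2$ by \eqref{eq:top}, and no point is heavy at very small scales because $\mu$ has a bounded density.

\begin{lem}\label{lem:span}
Let $x$ be heavy at scale $s$. Then $B_s(x)$ meets $A_s$, and there are functions $b_0,\dots,b_k$ on $B_{15s}(x)$ with $\Delta b_i=n$ and $|\nabla b_i|\le Cs$, such that
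\[
\fint_{B_{15s}(x)}|\nabla^2b_i-g|^2\le C_\eta\,\epsilon_s(x),\qquad\fint_{B_{4s}(x)}\Big|\sum_{i=1}^ka_i\nabla(b_i-b_0)\Big|^2\ge c_\eta s^2|a|^2\quad\text{for all }a\in\R^k .
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:pinched} and Chebyshev's inequality, the set
\[
Y=\{y\in B_s(x)\cap A_s:e_s(y)\le4\epsilon_s(x)/\eta\}
\]
has $\mu(Y)\ge\eta s^k/2$. For $y\in Y$, let $b_y$ be the function given by Lemma \ref{lem:euler} on $B_{16s}(y)\supset B_{15s}(x)$. It satisfies all the required conditions on a single $b_i$.

Write $\|V\|^2=\fint_{B_{4s}(x)}|V|^2$. For $y,y'\in Y$, the function $f=b_y-b_{y'}$ is harmonic. The $C^0$-estimate of Lemma \ref{lem:euler} gives $f(y')-f(y)\ge d(y,y')^2-o(1)s^2$. A minimising geodesic from $y$ to $y'$ stays in $B_{2s}(x)$, where $|\nabla f|\le C\|\nabla f\|$ by (F3). Therefore
\begin{equation}\label{eq:embed}
d(y,y')\le C\|\nabla b_y-\nabla b_{y'}\|+o(1)s .
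\end{equation}

Let $\ell=c\eta$. Suppose that all the $\nabla b_y$, for $y\in Y$, lie within distance $\ell s$ of an affine subspace of dimension at most $k-1$. As $\|\nabla b_y\|\le Cs$, \eqref{eq:embed} shows that $Y$ is covered by $C\ell^{1-k}$ balls of radius $C\ell s$. Then $\mu(Y)\le C\ell s^k$ by \eqref{eq:ahlfors}, which is impossible if $c$ is small.

Hence we can choose $y_0,\dots,y_k\in Y$ successively, so that each $\nabla b_{y_i}$ is at distance at least $\ell s$ from the affine span of the previous ones. The Gram matrix of the $k$ differences $\nabla(b_{y_i}-b_{y_0})$ has determinant at least $(\ell s)^{2k}$ and entries at most $Cs^2$. This bounds its smallest eigenvalue from below as claimed.
\end{proof}

In the setting of this lemma, let $v_1,\dots,v_k$ be linear combinations of the $b_i-b_0$ with $\fint_{B_{4s}(x)}\langle\nabla v_a,\nabla v_b\rangle=\delta_{ab}$. We call $v=(v_1,\dots,v_k)$ a \emph{splitting map} at $(x,s)$. It is harmonic, and $|\nabla v|\le C_\eta$. By the lemma and (F1),
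\begin{equation}\label{eq:split}
s^2\fint_{B_{15s}(x)}|\nabla^2v|^2\le C_\eta\,\epsilon_s(x),\qquad\fint_{B_{15s}(x)}|\langle\nabla v_a,\nabla v_b\rangle-\delta_{ab}|=o(1).
\end{equation}
By (F3), the gradient bound then improves to $|\nabla v|\le C$ on $B_{14s}(x)$.

\begin{Def}
A point $z$ is \emph{central} at scale $s$ if there is a function $b$ on $B_{6s}(z)$ with
\[
\Delta b=n,\qquad\fint_{B_{6s}(z)}|\nabla^2b-g|^2\le\gamma,\qquad\big|b-\tfrac12d(z,\cdot)^2\big|\le\gamma s^2 .
\]
\end{Def}

\begin{lem}\label{lem:central}
Let $Z$ be the set of points of $B_1(x_0)$ which are heavy but not central at some scale. Then $\mu(Z)\le C_\eta\kappa$.
\end{lem}

\begin{proof}
Let $x$ be heavy at scale $s$, and let $b_0,\dots,b_k$ be given by Lemma \ref{lem:span}. Let $U$ be the set defined in Proposition \ref{prop:trace}, for parameters $\tau$ and $\theta=c_1\tau^2$ to be chosen in terms of $\gamma$ and $\eta$. We claim that every $z\in B_s(x)\setminus U$ is central at scale $s$.

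By the definition of $U$, there is a unit vector $a\in\R^{k+1}$ with $\fint_{B_{\theta s}(z)}|\sum a_i\nabla b_i|^2<\tau^2s^2$. Write
\[
\sum_{i=0}^ka_ib_i=m\,b_0+\sum_{i=1}^ka_i(b_i-b_0),\qquad m=\sum_{i=0}^ka_i .
\]
By \eqref{eq:split}, the lower bound of Lemma \ref{lem:span} persists on $B_{\theta s}(z)$, up to a factor $2$, once $\kappa$ is small. Hence $c_\eta|(a_1,\dots,a_k)|\le\tau+C|m|$. Since $|a|=1$, it follows that $|m|\ge c_\eta$ if $\tau$ is small. The function $b=m^{-1}\sum a_ib_i$ then satisfies $\Delta b=n$ and
\[
|\nabla b|\le C_\eta s,\qquad\fint_{B_{15s}(x)}|\nabla^2b-g|^2=o(1),\qquad\fint_{B_{\theta s}(z)}|\nabla b|\le C_\eta\tau s ,
\]
where $C_\eta$ does not depend on $\tau$.

Let $p\in B_{6s}(z)$. By the segment inequality (F4), there are points $z'\in B_{\theta s}(z)$ and $p'\in B_{\theta s}(p)$ such that $|\nabla b|(z')\le C_\eta\tau s$, and such that the integral of $|\nabla^2b-g|$ along a minimising geodesic from $z'$ to $p'$ is $o(1)s$. Integrating twice along this geodesic and using the Lipschitz bound on $b$, we get
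\[
\big|b(p)-b(z)-\tfrac12d(z,p)^2\big|\le\big(C_\eta\tau+C_\eta\theta+o(1)\big)s^2 .
\]
This is at most $\gamma s^2$ when $\tau$ and then $\kappa$ are small. Thus $b-b(z)$ shows that $z$ is central, as claimed.

By Proposition \ref{prop:trace}, the points of $B_s(x)$ which are not central at scale $s$ therefore have measure at most $C_\eta s^k\epsilon_s(x)=C_\eta\int_{B_s(x)}e_s\,d\mu$. Now let $x$ run over a maximal $s$-separated set of points which are heavy at scale $s$. The balls $B_s(x)$ cover all such points and have bounded overlap. Summing over $x$, and then over $s$, gives the lemma by \eqref{eq:carleson}.
\end{proof}

\subsection{A nondegenerate map to $\R^k$}\label{sub:map}

Let $u$ be a splitting map at $(x_0,2)$. It is defined on $B_{30}(x_0)$, and $|\nabla u|\le C$ on $B_{28}(x_0)$. Define the set of good points by
\[
\Omega=\Big\{x\in B_1(x_0)\setminus Z:\sum_s\epsilon_s(x)\le\sqrt\kappa\Big\}.
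\]
By \eqref{eq:carleson} and Lemma \ref{lem:central},
\begin{equation}\label{eq:bad}
\mu(B_1(x_0)\setminus\Omega)=o(1).
\end{equation}
We first show that, around a good point, $u$ keeps the properties of a splitting map at all heavy scales.

\begin{lem}\label{lem:nondeg}
If $x\in\Omega$ and $s\ge r_x$ is a scale, then
\[
s^2\fint_{B_{4s}(x)}|\nabla^2u|^2=o(1),\qquad\fint_{B_{4s}(x)}|\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}|=o(1).
\]
\end{lem}

\begin{proof}
For a function or map $f$, write $D_s(f)=s^2\fint_{B_{4s}(x)}|\nabla^2f|^2$. We will prove that
\begin{equation}\label{eq:summable}
\sum_{s\ge r_x}D_s(u)=o(1).
\end{equation}
By Lemma \ref{lem:span}, we can pick $y\in B_{r_x}(x)\cap A_{r_x}$. Then $y\in B_s(x)\cap A_s$ for all scales $s\ge r_x$. By \eqref{eq:BG} we have $S(x,r_x)\ge w_0-C$, so that $S(x,\cdot)$ varies by at most $C$ on $[r_x,K]$.

Fix a scale $s\ge r_x$, and let $v$ be a splitting map at $(x,s)$. Decompose each component of $u$ as $u_a=\sum_bm_{ab}v_b+z_a$, with $\nabla z_a$ orthogonal to all the $\nabla v_b$ in $L^2(B_{4s}(x))$. The coefficients satisfy $|m_{ab}|\le C$. By \eqref{eq:split}, Corollary \ref{cor:poincare} applies at $y$, with $r=s$ and $B=B_{4s}(x)$. Together with (F3), it gives
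\[
\sup_{B_{3s}(x)}|\nabla z_a|^2\le C\fint_{B_{4s}(x)}|\nabla z_a|^2\le CD_s(z_a)\le CD_s(u)+C_\eta\epsilon_s(x).
\]

Apply Lemma \ref{lem:average} to $f=|\nabla z_a|^2$, with centre $x$, between the radii $r_x$ and $3s$. Here $\Delta f=2|\nabla^2z_a|^2\ge0$. For each scale $t\in[r_x,s/4]$, the radii $\rho\in[6t,12t]$ contribute at least $cD_t(z_a)$ to the integral in that lemma. Therefore
\[
\sum_{r_x\le t\le s/4}D_t(z_a)\le C\sup_{B_{3s}(x)}|\nabla z_a|^2\le CD_s(u)+C_\eta\epsilon_s(x).
\]
Let $J$ be a positive integer. For $2^{-J-1}s\le t\le s$ we have $D_t(v)\le C(J)C_\eta\epsilon_s(x)$ by \eqref{eq:split}. Hence
\begin{equation}\label{eq:hole}
\sum_{\substack{2\le j\le J+1\\2^{-j}s\ge r_x}}D_{2^{-j}s}(u)\le C_0D_s(u)+C(J)C_\eta\,\epsilon_s(x),
\end{equation}
where $C_0=C_0(n)$ does not depend on $J$.

Fix $J\ge2C_0$ and sum \eqref{eq:hole} over all scales $s\in[r_x,2]$. Each scale $t\in[r_x,2^{-J}]$ occurs $J$ times on the left-hand side. The finitely many scales $t>2^{-J}$ have $D_t(u)=o(1)$, by \eqref{eq:split} at $(x_0,2)$. Since $\sum_s\epsilon_s(x)\le\sqrt\kappa$, we obtain
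\[
(J-C_0)\sum_{r_x\le t\le2^{-J}}D_t(u)=o(1),
\]
and \eqref{eq:summable} follows.

For the second estimate, apply Lemma \ref{lem:average} to $f=\langle\nabla u_a,\nabla u_b\rangle$, now with centre $y$, between the radii $s$ and $2$. We have $|f|\le C$ and $|\Delta f|\le C|\nabla^2u|^2$, and $S(y,\cdot)$ varies by at most $\kappa$ on this range. Hence
\[
\Big|\fint_{B_s(y)}f-\fint_{B_2(y)}f\Big|\le C\kappa+C\sum_{t\ge r_x}D_t(u)=o(1).
\]
By \eqref{eq:split}, $\fint_{B_2(y)}f=\delta_{ab}+o(1)$. Finally, (F1) shows that the mean oscillation of $f$ on $B_{4s}(x)\supset B_s(y)$ is at most $CD_s(u)^{1/2}=o(1)$.
\end{proof}

In the next lemma, it is important that the constant does not depend on $\eta$.

\begin{lem}\label{lem:separate}
If $\gamma=\gamma(n)$ is small enough, there is $c=c(n)>0$ such that
\[
|u(x)-u(x')|\ge c\,d(x,x')
\]
for all $x,x'\in\Omega$ with $d(x,x')\ge\frac1{10}\max(r_x,r_{x'})$.
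\end{lem}

\begin{proof}
Let $d=d(x,x')<2$, and choose a scale $s\ge\max(r_x,r_{x'})$ with $d\le s\le10d$. Both points are heavy at scale $s$ and lie outside $Z$, so they are central at this scale. Let $b$ and $b'$ be the corresponding functions. Then $f=b-b'$ is harmonic on $B_{5s}(x)$, with $|f|\le Cs^2$. By (F3), $|\nabla f|\le Cs$ on $B_{4s}(x)$. Moreover,
\[
\fint_{B_{4s}(x)}|\nabla^2f|^2\le C\gamma,\qquad f(x')-f(x)\ge d^2-4\gamma s^2 .
\]

Write $f=\sum_am_au_a+z$, with $\nabla z$ orthogonal to all the $\nabla u_a$ in $L^2(B_{4s}(x))$. By Lemma \ref{lem:nondeg}, $|m_a|\le Cs$, and the span of the $\nabla u_a$ satisfies the hypothesis of Corollary \ref{cor:poincare}. Applying that corollary at a point of $B_s(x)\cap A_s$, and then (F3), we find
\[
\sup_{B_{2s}(x)}|\nabla z|^2\le Cs^2\fint_{B_{4s}(x)}|\nabla^2z|^2\le\big(C\gamma+o(1)\big)s^2 .
\]
Consequently
\[
Cs\,|u(x')-u(x)|\ge f(x')-f(x)-|z(x')-z(x)|\ge d^2-\big(C\sqrt\gamma+o(1)\big)s^2 .
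\]
Since $s\le10d$, the right-hand side is at least $d^2/2$ when $\gamma$ and $\kappa$ are small.
\end{proof}

We can now complete the argument.

\begin{proof}[Proof of Theorem \ref{thm:L2}]
Fix $\gamma$ as in Lemma \ref{lem:separate}. By the Vitali lemma, there are points $x_i\in\Omega$ such that, with $r_i=r_{x_i}$, the balls $B_{r_i/10}(x_i)$ are disjoint and the balls $B_{r_i/2}(x_i)$ cover $\Omega$. By Lemma \ref{lem:separate}, the Euclidean balls with centres $u(x_i)$ and radii $cr_i$ are disjoint. They lie in a ball of radius $C$ in $\R^k$, because $|\nabla u|\le C$. Hence
\[
\sum_ir_i^k\le C_1,
\]
where $C_1$ depends only on $n$. On the other hand, $x_i$ is not heavy at scale $r_i/2$. Therefore
\[
\mu(\Omega)\le\sum_i\mu(B_{r_i/2}(x_i))\le C_1\eta .
\]

Fix $\eta$ so that $C_1\eta\le\frac18$. Next fix $\kappa$ small enough for all the above lemmas to apply, and so that $\mu(B_1(x_0)\setminus\Omega)\le\frac18$, which is possible by \eqref{eq:bad}. Finally, fix $N$ as in Lemma \ref{lem:pinched}. All these choices depend only on $n$. They give $\mu(B_1(x_0))\le\frac14$, contradicting \eqref{eq:top}. Thus \eqref{eq:assume} is impossible, and $\Theta\le C$.
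\end{proof}

\section{Degenerations in the moduli space}\label{sec:moduli}

We now return to $G_2$-manifolds. In \S\ref{sub:periods} we bound the diameter in terms of the periods, and in \S\ref{sub:distance} we convert this into a bound in terms of the distance. In \S\ref{sub:lines} we show that every line in the moduli space degenerates. We denote by $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ the eigenvalues of the Laplacian on functions.

\subsection{Periods and diameter}\label{sub:periods}

\begin{thm}\label{thm:period}
There are universal constants $\alpha,C>0$ such that every compact $G_2$-manifold $(M,\varphi)$ of unit volume satisfies
\[
P([\varphi])^\alpha\le C\diam(M,g_\varphi),\qquad\text{and}\qquad P([\varphi])^\alpha\sqrt{\lambda_j}\le Cj\quad\text{for all }j\ge1 .
\]
\end{thm}

\begin{proof}
Let $D$ be the diameter. Theorem \ref{thm:L2} with $n=7$ and $r=2D$, together with \eqref{eq:CW}, gives $P([\varphi])\le CD^{3+7N}$. This is the first claim, with $\alpha=1/(3+7N)$. The second follows from Cheng's inequality $\lambda_j\le C(n)j^2D^{-2}$, valid in nonnegative Ricci curvature \cite{Cheng}.
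\end{proof}

\begin{rem}
The theorem involves no path, and applies to all components of the moduli space at once. Let $\mathcal C\subset H^3(M)$ be a closed cone on which $P$ is positive away from the origin. Then $\diam(M,g_\varphi)\ge c\,|[\varphi]|^\alpha$ for all $\varphi$ of unit volume with $[\varphi]\in\mathcal C$, where $c$ depends on $\mathcal C$ and on the chosen norm. Thus the periods cannot diverge inside $\mathcal C$ unless the metric collapses at a polynomial rate.
\end{rem}

\subsection{The distance conjecture along lines}\label{sub:distance}

\begin{thm}\label{thm:distance}
Let $M$ be a compact $7$-manifold with $b^1(M)=0$, and let $\{\varphi_s\}_{s\in(0,1]}$ be an affine path in $\M$ with $[\varphi_s]=\xi+s\zeta$. Assume that $\langle p_1(M)\cup\xi,[M]\rangle\neq0$. Denote by $D(s)$ and $\lambda_j(s)$ the diameter and the eigenvalues of the unit-volume structure $\hat\varphi_s$, and by $L(s)$ the length in $\M_1$ of the path $\{\hat\varphi_t\}_{t\in[s,1]}$. Then the following hold, with constants $A$ independent of $s$ and $j$:
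\begin{enumerate}[(i)]
\item $D(s)\ge A^{-1}\Vol(\varphi_s)^{-3\alpha/7}$. In particular, $\hat\varphi_s$ collapses if $\Vol(\varphi_s)\to0$.
\item If $\Vol(\varphi_s)=O(s^\beta)$ for some $\beta>0$, and $\alpha'=\alpha\sqrt{3\beta}/7$, then
\[
D(s)\ge A^{-1}e^{\alpha'L(s)}\qquad\text{and}\qquad\sqrt{\lambda_j(s)}\le A\,j\,e^{-\alpha'L(s)}\quad\text{for all }j\ge1 .
\]
\end{enumerate}
The bounds in (ii) remain true if $L(s)$ is replaced by the distance from $\hat\varphi_1$ to $\hat\varphi_s$.
\end{thm}

\begin{proof}
Since $p_1(M)\neq0$, the affine function $P(\xi+s\zeta)$ is positive on $(0,1]$ by \eqref{eq:CW}. It is nonzero at $s=0$, and so it is bounded below by a positive constant. With $\nu=\Vol(\varphi_s)^{3/7}$ we have $P([\hat\varphi_s])=P([\varphi_s])/\nu(s)$. Hence Theorem \ref{thm:period} gives
\begin{equation}\label{eq:nu}
D(s)\ge A^{-1}\nu(s)^{-\alpha},\qquad\sqrt{\lambda_j(s)}\le A\,j\,\nu(s)^\alpha ,
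\end{equation}
which proves (i).

To estimate the length, we use a weighted version of the energy computation in \cite{LIncomplete}. Put $a(s)=s\nu'(s)/\nu(s)$. As $\nu$ is positive and concave on $(0,1]$, we have $a\le1$. Differentiating $a$ gives
\[
-\frac{s\nu''}\nu=(\log\nu)'-a'-\frac{a^2}s\le(\log\nu)'-a' .
\]
By \eqref{eq:speed} and the Cauchy--Schwarz inequality,
\[
L(s)^2\le\log\frac1s\int_s^1\Big(-7\,\frac{t\,\nu''(t)}{\nu(t)}\Big)dt\le7\log\frac1s\,\Big(\log\frac{\nu(1)}{\nu(s)}+1-a(1)\Big).
\]
If $\Vol(\varphi_s)=O(s^\beta)$, then $\log\frac1s\le\frac7{3\beta}\log\frac1{\nu(s)}+O(1)$. It follows that
\[
L(s)\le\frac7{\sqrt{3\beta}}\log\frac1{\nu(s)}+O(1),
\]
and (ii) is a consequence of \eqref{eq:nu}. The last claim holds because the distance is at most the length.
\end{proof}

\begin{rem}
In the physics literature, infinite-distance limits are often described by rays $\zeta+t\xi$, with $t\to\infty$, along which the potential behaves as $\F=-m\log t+O(1)$ \cite{LMMV}. Dividing the $3$-form by $t=1/s$ turns such a ray into a path as above, with $\beta=(7-m)/3$. Thus if $m<7$ and $P(\xi)\neq0$, the Kaluza--Klein tower becomes exponentially light even at fixed volume, with rate at least $\alpha\sqrt{7-m}/7$. The value $m=7$ is that of a pure rescaling. Stretching the neck of a twisted connected sum gives a ray of this kind \cite{Nordstrom}, with $m=3$. There $P(\xi)>0$ because the cross-section of the neck is not flat, and the tower is the one studied in \cite{LNeck}.
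\end{rem}

\subsection{Every line degenerates}\label{sub:lines}

When $p_1(M)\neq0$, rescaling identifies $\M_1$ with the affine slice $\{P=1\}$ of $\M$. The projective lines in $\M_1$ correspond to the affine lines in this slice. We show that each of them has an end where the hypothesis on $p_1$ in Theorem \ref{thm:distance} is satisfied.

\begin{thm}\label{thm:lines}
Let $(M,\varphi)$ be a compact $G_2$-manifold with $b^1(M)=0$ and $p_1(M)\neq0$, for instance one with holonomy $G_2$. Let $\zeta\in H^3(M)$ be nonzero with $P(\zeta)=0$. Let $\{\varphi_t\}_{t\in(t_-,t_+)}$ be the maximal affine path through $\varphi$ with $[\varphi_t]=[\varphi]+t\zeta$.

Then at least one of $t_\pm$ is finite. At a finite endpoint, the limit class $\xi$ satisfies $P(\xi)>0$, and
\[
\diam(M,g_{\hat\varphi_t})+\sup_M|\Rm(g_{\hat\varphi_t})|\longrightarrow\infty .
\]
In particular, if $b^3(M)\ge2$, then no connected component of the quotient of $\M_1$ by the full diffeomorphism group is compact.
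\end{thm}

\begin{proof}
The classes $\zeta$ and $[\varphi_t]$ are not proportional, since $P$ vanishes on the first but not on the second. By \eqref{eq:speed}, the positive function $\nu(t)$ is therefore strictly concave, and cannot be defined on all of $\R$. Suppose for instance that $t_+<\infty$. Then $P(\xi)=P([\varphi])>0$, and $\nu$ has a finite limit $\nu_+\ge0$ at $t_+$.

Assume that the diameter and the curvature of $\hat\varphi_{t_i}$ stay bounded along a sequence $t_i\to t_+$. Theorem \ref{thm:period} implies that $\nu_+>0$. Thus the convex function $\F$ has a finite limit at $t_+$, and Taylor's formula gives
\begin{equation}\label{eq:finiteenergy}
\int_0^{t_+}(t_+-t)\,\F''(t)\,dt<\infty .
\end{equation}

By Cheeger--Gromov compactness, after passing to a subsequence and pulling back by diffeomorphisms, the $\varphi_{t_i}$ converge smoothly to a torsion-free $G_2$-structure. Near this limit, the moduli space is identified with a ball in $H^3(M)$ on which $\G$ is close to a constant inner product. Both the affine structure and $\G$ are invariant under diffeomorphisms. Hence, writing $m_i=\F''(t_i)^{1/2}$ for the $\G$-norm of $\zeta$ at $t_i$, there is $\delta>0$ such that for large $i$ the path is defined on $[t_i,t_i+2\delta/m_i]$, with $\F''\ge m_i^2/2$ on this interval. Therefore
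\[
\int_{t_i}^{t_+}(t_+-t)\,\F''(t)\,dt\ge\frac\delta{m_i}\cdot\frac\delta{m_i}\cdot\frac{m_i^2}2=\frac{\delta^2}2 ,
\]
which contradicts \eqref{eq:finiteenergy}. The last assertion follows, since the diameter and the curvature would be bounded on a compact component.
\end{proof}

\subsection{Further comments}

Theorem \ref{thm:distance} does not settle the distance conjecture for $G_2$-manifolds in full. It leaves out the lines whose limit class is annihilated by $p_1(M)$, and those along which the volume does not vanish to positive order. For paths which are not affine, Theorem \ref{thm:period} still forces collapse whenever $P([\hat\varphi])$ diverges, but one also needs an upper bound on the distance in terms of this period. Our exponent $\alpha$ is universal but not explicit, since (F5) and (F6) are proved by compactness in the non-collapsed, almost Euclidean regime. We do not expect it to be sharp.

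Theorem \ref{thm:period} has counterparts for the other Ricci-flat holonomy groups, with the same proof. One replaces $P([\varphi])$ by $\langle c_2\cup[\omega]^{m-2},[M]\rangle$ for a K\"ahler manifold with holonomy contained in $SU(m)$, $m\ge3$, and by the absolute value of the pairing of $p_1$ with the Cayley form for a $Spin(7)$-manifold.

Finally, the parallel spinor was used only to prove Lemma \ref{lem:gap}. A proof of this lemma for arbitrary Ricci-flat metrics would extend Theorem \ref{thm:L2} to all compact Ricci-flat manifolds.

\end{document}
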